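\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\epsilon}
\newcommand{\inr}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dv}{div}

\begin{document}

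\title{Sharp Stability and Unequal Surface Tensions\\ in the Gaussian Multi-Bubble Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Milman and Neeman proved that, for $2\le q\le n+1$, simplicial clusters uniquely minimize Gaussian perimeter among partitions of $\R^n$ into $q$ cells of given measures. We strengthen this to a sharp, dimension-free quantitative inequality. The perimeter deficit controls the square of the distance to a simplicial cluster, as well as the $L^2$ oscillation of the normals, with a constant depending only on the given measures.

We also extend the theorem to all Euclidean surface tensions and any number of cells. If the interface between cells $i$ and $j$ has tension $|c_i-c_j|$, where $c_1,\dots,c_q\in\R^n$ are distinct, then the minimizers are exactly the rotated power diagrams of these points. The underlying inequality concerns vector-valued maps, and holds on every complete weighted manifold with Bakry--\'Emery Ricci curvature at least $1$. The proofs use no regularity theory for minimizing clusters.
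\end{abstract}

\section{Introduction}

Write $\gamma$ for the standard Gaussian probability measure on $\R^n$, and $\gamma^{n-1}$ for the Hausdorff measure $\calH^{n-1}$ multiplied by the density of $\gamma$. By a theorem of Sudakov--Tsirelson \cite{ST} and Borell \cite{Borell}, halfspaces have the least Gaussian perimeter $\gamma^{n-1}(\partial^*U)$ among sets $U$ of given measure. Here $\partial^*$ is the reduced boundary; see \cite{Maggi} for background.

A \emph{$q$-cluster} is a partition $\Omega=(\Omega_1,\dots,\Omega_q)$ of $\R^n$, up to null-sets, into Borel cells of finite Gaussian perimeter. Its measure $\gamma(\Omega)=(\gamma(\Omega_i))_i$ lies in the probability simplex $\Delta\subset\R^q$. Its interfaces are $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$, with unit normal $\n_{ij}$ pointing from $\Omega_i$ to $\Omega_j$, and its perimeter is
\[
P_\gamma(\Omega):=\sum_{i<j}\gamma^{n-1}(\Sigma_{ij}).
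\]
A cluster is \emph{simplicial} if it consists of the Voronoi cells of $q$ equidistant points. The Gaussian Multi-Bubble Theorem of Milman and Neeman \cite[Theorems 1.1 and 1.2]{MN} states that for $2\le q\le n+1$ and $v\in\interior\Delta$, the minimizers of $P_\gamma$ subject to $\gamma(\Omega)=v$ are exactly the simplicial clusters of measure $v$. Our first result adds a sharp remainder term, in the same range of parameters.

\begin{theorem}[Sharp Dimension-Free Stability]\label{thm:stability}
For every $q\ge2$ and $v\in\interior\Delta$ there is $\kappa=\kappa(v)>0$ with the following property. For every $n\ge q-1$ and every $q$-cluster $\Omega$ in $\R^n$ of measure $v$, there is a simplicial cluster $\Omega^0$ of measure $v$, with constant normals $\n^0_{ij}$, such that
\begin{equation}\label{eq:main}
P_\gamma(\Omega)-P_\gamma(\Omega^0)\ge\kappa\bigg[\Big(\sum_i\gamma(\Omega_i\triangle\Omega^0_i)\Big)^2+\sum_{i<j}\int_{\Sigma_{ij}}|\n_{ij}-\n^0_{ij}|^2\,d\gamma^{n-1}\bigg].
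\end{equation}
\end{theorem}

The constant does not depend on $n$. For $n\ge2$ the exponent $2$ in the first term cannot be lowered (Section \ref{sec:conclude}).

Our second result replaces the regular simplex by an arbitrary finite set. Let $c=(c_1,\dots,c_q)$ be distinct points, called \emph{sites}, which affinely span $\R^k$. Set
\[
d_{ij}:=|c_i-c_j|,\qquad P_c(\Omega):=\sum_{i<j}d_{ij}\,\gamma^{n-1}(\Sigma_{ij}).
\]
Given $\lambda\in\R^q$ and a linear map $O:\R^n\to\R^k$ with $OO^T=\Id$, the \emph{power cluster} $\Omega(O,\lambda)$ has the cells
\[
\Omega_i(O,\lambda):=\{x\in\R^n:\inr{c_i}{Ox}+\lambda_i>\inr{c_j}{Ox}+\lambda_j\ \text{ for all }j\ne i\}.
\]
When $n\ge k$, there are power clusters of every measure $v\in\interior\Delta$. They all have the same value of $P_c$, denoted $I_c(v)$, which does not depend on $n$ (Lemma \ref{lem:dual}). If all $d_{ij}=1$, then $k=q-1$, $P_c=P_\gamma$, and the power clusters are the simplicial ones.

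\begin{theorem}[Multi-Bubble Theorem with Euclidean Tensions]\label{thm:tensions}
Let $q\ge2$ and $n\ge1$ be arbitrary, let $c$ be as above, and let $v\in\interior\Delta$.
\begin{enumerate}[(i)]
\item Every $q$-cluster $\Omega$ in $\R^n$ of measure $v$ satisfies $P_c(\Omega)\ge I_c(v)$.
\item Equality holds if and only if $n\ge k$ and $\Omega$ is a power cluster, up to null-sets.
\item If the sites are affinely independent, then Theorem \ref{thm:stability} holds for $P_c$ and power clusters, with $\kappa=\kappa(c,v)>0$.
\end{enumerate}
\end{theorem}

Part (i) is a special case of an inequality for maps. The \emph{maximal covariance} of a probability measure $\nu$ on $\R^k$ with finite second moment is
\[
\MC(\nu):=\sup\{\E\inr{Y}{Z}:\ Y\sim\nu,\ Z\text{ standard Gaussian in }\R^k\},
\]
the supremum being over all couplings. Let $\norm{\cdot}_*$ be the nuclear norm, that is, the sum of the singular values. For a map $u$ of locally bounded variation, $\norm{Du}_*$ is the variation of the matrix-valued measure $Du$ in this norm.

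\begin{theorem}[Vector-Valued Comparison]\label{thm:maps}
Let $(\M^n,g)$ be a complete connected Riemannian manifold without boundary. Let $\mu=e^{-W}\mathrm{vol}_g$ be a probability measure, with $W$ smooth and $\mathrm{Ric}_g+\nabla^2W\ge g$. Then every $u\in L^2(\mu;\R^k)$ of locally bounded variation satisfies
\begin{equation}\label{eq:maps}
\TV_*(u):=\int_\M e^{-W}\,d\norm{Du}_*\ \ge\ \MC(u_\#\mu).
\end{equation}
In particular, every $q$-cluster on $\M$ of measure $v\in\interior\Delta$ satisfies
\[
\sum_{i<j}d_{ij}\int_{\Sigma_{ij}}e^{-W}d\calH^{n-1}\ge I_c(v).
\]
\end{theorem}

If $u$ is the gradient of a convex function on $(\R^k,\gamma)$, then $\TV_*(u)=\int\inr{u}{x}d\gamma$, so \eqref{eq:maps} is an equality. Thus Brenier's monotone rearrangement \cite{Brenier} does not increase $\TV_*$. For $k=1$ in Gauss space, this is the $L^1$ case of Ehrhard's rearrangement inequality \cite{Ehrhard}.

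\subsection{Earlier and Related Results}

\begin{itemize}
\item \emph{Stability for one bubble.} For $q=2$, Cianchi, Fusco, Maggi and Pratelli \cite{CFMP} obtained the sharp exponent with a constant depending on $n$. Dimension-free estimates were found by Mossel and Neeman \cite{MoN} and by Eldan \cite{Eldan}, whose bound is sharp up to a logarithm. The case $q=2$ of Theorem \ref{thm:stability}, with an explicit constant, is due to Barchiesi, Brancolini and Julin \cite{BBJ}.

\item \emph{Stability for several bubbles.} The closest earlier result is Heilman's \cite{Heilman}. He gave a stability statement in terms of first moments for $q=3$, and for $q>3$ conditionally on a finite-dimensional optimization problem. For unweighted double bubbles, the sharp exponent was obtained by Cicalese, Leonardi and Maggi \cite{CLM} in the plane, and by Zhang \cite{Zhang} in $\R^n$ with a constant depending on $n$. We know of no earlier unconditional estimate like \eqref{eq:main} for $q\ge4$, even in a fixed dimension.

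\item \emph{Unequal tensions.} Lawlor \cite{Lawlor} solved the Euclidean double-bubble problem with unequal tensions, and Qin \cite[Theorem 5.8]{Qin} proved a Gaussian double-bubble theorem of this kind. Both concern $q=3$.

\item \emph{Curvature.} For $q=2$, or $k=1$, Theorem \ref{thm:maps} amounts to the isoperimetric inequality of Bakry and Ledoux \cite{BL}. For equal tensions and $\M=\R^n$, its assertion about clusters was derived in \cite[Section 12.4]{MN} from Caffarelli's contraction theorem, which is a Euclidean tool.

\item \emph{The sphere and Euclidean space.} Following the structure theory of Milman and Neeman \cite{MN2}, proofs of the multi-bubble conjectures on $\mathbb S^n$ and $\R^n$ for all $q\le n+2$ have recently been given by Wang \cite{Wang}, by Lu, Wang, Xia and Zhang \cite{LWXZ}, and by Xu \cite{Xu}. Their main theorems concern equal tensions and have no remainder term. Their method is closely related to ours, as we now explain.
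\end{itemize}

\subsection{Ingredients of the Proof}

The papers \cite{Wang,LWXZ,Xu} share a scheme. The value of a semi-discrete transport problem is concave in the Gram matrix of the sites. The tangent inequality gives a sharp bound on the first moments of any partition. That bound becomes a differential inequality for the deficit along M\"obius orbits. Sections \ref{sec:concave} and \ref{sec:flow} carry out the Gaussian counterpart of this scheme, for which we claim no priority. In particular, Corollary \ref{cor:moment} is the analogue of their moment inequality. The further ingredients are as follows.

\begin{itemize}
\item We derive the concavity from H\"ormander's $L^2$ method \cite{Hormander,Demailly}, applied to the Hessian metric of a smooth convex function. This avoids any analysis of junctions. The resulting second-variation estimate is related to the stability of flat Gaussian partitions, proved by Milman and Xu \cite{MX}.
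\item We integrate the moment inequality along the heat flow, for all Gram matrices, in the spirit of \cite{BL,CK,Eldan}. This proves Theorem \ref{thm:maps}. It also shows that the perimeter deficit dominates an average of the moment deficits of translated and dilated copies of the cluster.
\item Each copy is then close to a power cluster, but that cluster varies with the copy. A smoothing estimate shows that this variation is of lower order. A Hardy-type inequality handles the region far from the apex, where the moment estimates degenerate. Together they give \eqref{eq:main} with no logarithmic loss.
\item For affinely dependent sites, uniqueness requires strict concavity on the boundary of the cone of Gram matrices. We obtain it from the codimension-two faces of the power diagram.
\end{itemize}

Section \ref{sec:model} describes the model clusters, and Section \ref{sec:concave} proves the concavity. Theorems \ref{thm:maps} and \ref{thm:tensions}(i) are proved in Section \ref{sec:flow}, stability in Section \ref{sec:stability}, and uniqueness in Section \ref{sec:unique}. Section \ref{sec:conclude} discusses sharpness and open questions. The $L^2$ estimate is proved in the Appendix.

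\section{Model Power Clusters}\label{sec:model}

We write $\gamma$ for the standard Gaussian measure in any dimension. For matrices, $\inr{A}{B}=\tr(A^TB)$ and $\norm{\cdot}$ is the Hilbert--Schmidt norm. Let $E=\{\lambda\in\R^q:\sum_i\lambda_i=0\}$. Derivatives on $\Delta$, and inverses and positivity of $q\times q$ matrices, refer to $E$.

Translating the sites changes neither $P_c$ nor the family of power clusters, so sites will always sum to zero. Points $b_1,\dots,b_q\in\R^m$ with sum zero are the rows of a map $B:\R^m\to E$. Their Gram matrix $G=BB^T$ determines, and is linearly determined by, the numbers $|b_i-b_j|^2$. We have $G>0$ exactly when the $b_i$ are affinely independent. The injective map with rows $c_i$ is denoted $C:\R^k\to E$.

For $G=BB^T$, $\lambda\in E$ and $v\in\interior\Delta$, define
\begin{equation}\label{eq:h}
\Psi(\lambda,G):=\int\max_i(Bz+\lambda)_i\,d\gamma(z),\qquad h(v,G):=\min_{\lambda\in E}\big\{\Psi(\lambda,G)-\inr{\lambda}{v}\big\}.
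\end{equation}
Since $\Psi(\lambda,G)\ge\max_i\lambda_i$, the minimum is attained and $0\le h(v,G)\le\Psi(0,G)$. The function $h$ is concave in $v$, and $|h(v,BB^T)-h(v,B'B'^T)|\le\norm{B-B'}$. Hence $h$ is jointly continuous. The next lemma is the usual duality of semi-discrete optimal transport.

\begin{lemma}\label{lem:dual}
Let $v\in\interior\Delta$ and $B:\R^m\to E$, and let $\lambda$ be a minimizer in \eqref{eq:h}.
\begin{enumerate}[(i)]
\item Let $f$ be a $\Delta$-valued random vector of mean $v$, and let $Z$ be a standard Gaussian vector in $\R^m$ on the same probability space. Put $M=\E fZ^T$. Then
\[
h(v,BB^T)-\inr{B}{M}=\E\big[\max_j(BZ+\lambda)_j-\inr{f}{BZ+\lambda}\big]\ge0 .
\]
\item Suppose the $b_i$ are distinct. The minimizers are exactly those $\lambda\in E$ for which the cells $\{z:(Bz+\lambda)_i>(Bz+\lambda)_j\ \forall j\ne i\}$ have measures $v_i$. Let $\Sigma^0_{ij}$ be their interfaces, $A_{ij}=\gamma^{m-1}(\Sigma^0_{ij})$, $\nu_{ij}=(b_j-b_i)/|b_j-b_i|$ and $\psi(z)=\max_i(Bz+\lambda)_i$. Then
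\begin{equation}\label{eq:hess}
\nabla^2\psi=\sum_{i<j}|b_i-b_j|\,\nu_{ij}\nu_{ij}^T\,\calH^{m-1}|_{\Sigma^0_{ij}},\qquad h(v,BB^T)=\sum_{i<j}|b_i-b_j|A_{ij}.
\end{equation}
\item $h(v,BB^T)=\MC(\sum_iv_i\delta_{b_i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. If the $b_i$ are distinct, ties have measure zero. So $\Psi$ is convex and differentiable in $\lambda\in\R^q$, and its gradient is the vector of measures of the cells. This characterizes the minimizers. The formula for the distributional Hessian holds because $\nabla\psi=b_i$ on the $i$-th cell. If $f$ is the vector of indicators of the cells, equality holds in (i), so
$h=\int\inr{\nabla\psi}{z}\,d\gamma$.
Gaussian integration by parts gives the second formula in \eqref{eq:hess}. This also proves (iii) for distinct $b_i$, and the general case follows by continuity.
\end{proof}

Taking $B=CO$, we see that every power cluster of measure $v$ has $P_c=h(v,CC^T)$. This is the number $I_c(v)$. For equal tensions, the Hessian formula below is in \cite[Section 2]{MN}.

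\begin{lemma}\label{lem:smooth}
The function $h$ is smooth on $\interior\Delta\times\{G>0\}$. Let $G=CC^T>0$, and let $A_{ij}$ be as in Lemma \ref{lem:dual}. Then all $A_{ij}>0$, and the matrix
\[
L=L(v,G):=\sum_{i<j}\frac{A_{ij}}{d_{ij}}(e_i-e_j)(e_i-e_j)^T
\]
is positive definite. Moreover,
\[
\nabla_vh=-\lambda,\qquad\nabla_v^2h=-L^{-1},\qquad\nabla_Gh=\tfrac12L,\qquad\tr(LG)=h .
\]
The matrix with rows $\int_{\Omega_i(O,\lambda)}x\,d\gamma$ is $LCO$.
\end{lemma}

\begin{proof}
The map $C$ is an isomorphism onto $E$, so the power cluster in $\R^{q-1}$ is an affine image of a simplicial one. Hence all $A_{ij}>0$. The function $\Psi$ is the convolution on $E$ of $\max_i\lambda_i$ with the Gaussian density of covariance $G$. It is therefore smooth, and $\nabla_G\Psi=\frac12\nabla^2_\lambda\Psi$. Increasing $\lambda_j$ moves $\Sigma^0_{ij}$ into cell $i$ at speed $1/d_{ij}$, so $\nabla_\lambda^2\Psi=L$. The implicit function theorem gives smoothness and the three derivatives. The trace identity is \eqref{eq:hess}. By the divergence theorem, the $i$-th moment is $\sum_{j\ne i}A_{ij}O^T(c_i-c_j)/d_{ij}$.
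\end{proof}

\section{Concavity in the Gram Matrix}\label{sec:concave}

The analytic input is the following estimate, proved in Appendix \ref{app:L2}. We write $|\xi|^2_{H^{-1}}=\inr{H^{-1}\xi}{\xi}$.

\begin{proposition}\label{prop:L2}
Let $\psi\in C^\infty(\R^m)$, and suppose that $H=\nabla^2\psi$ satisfies $\eps\,\Id\le H\le\eps^{-1}\Id$ for some $\eps>0$. For every symmetric matrix $S$ there is $\phi\in W^{1,2}_{\mathrm{loc}}(\R^m)$ such that
\[
\int|HSx-\nabla\phi|^2_{H^{-1}}\,d\gamma\le\int\tr(SHS)\,d\gamma .
\]
\end{proposition}

Below, $\zeta_\eps=\eps^{-m}\zeta(\cdot/\eps)$ is a standard compactly supported mollifier, positive near the origin.

\begin{lemma}\label{lem:poly}
In Lemma \ref{lem:dual}(ii), suppose that $m=q-1$ and that the $b_i$ are affinely independent. For every symmetric $S$ there is $w\in\R^m$ such that
\[
\sum_{i<j}|b_i-b_j|\int_{\Sigma^0_{ij}}\inr{Sx-w}{\nu_{ij}}^2\,d\gamma^{m-1}\le\int\inr{\nabla\psi}{S^2x}\,d\gamma=:\Lambda .
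\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:L2} to $\psi_\eps=\psi*\zeta_\eps+\eps|x|^2/2$, obtaining $H_\eps$ and $\phi_\eps$. As $\eps\to0$, we have $H_\eps\to\nabla^2\psi$ weakly as Radon measures, and
\[
\Lambda_\eps:=\int\tr(SH_\eps S)\,d\gamma=\int\inr{\nabla\psi_\eps}{S^2x}\,d\gamma\to\Lambda .
\]
For a compact set $K$, Cauchy--Schwarz gives
\[
\int_K|\nabla\phi_\eps|\,d\gamma\le\Big(\Lambda_\eps\int_K\tr H_\eps\,d\gamma\Big)^{1/2}+\int_K|H_\eps Sx|\,d\gamma .
\]
The right side is bounded as $\eps\to0$. It tends to zero if $K$ lies in an open cell, since there $H_\eps=\eps\,\Id$ for small $\eps$. Subtracting constants and using $BV$ compactness, we may assume that $\phi_\eps\to\phi$ in $L^1_{\mathrm{loc}}$, with $\phi$ constant on each cell. By affine independence, $\phi=\inr{\nabla\psi}{w}+\text{const}$ for some $w\in\R^m$. Thus $\nabla\phi_\eps\to(\nabla^2\psi)w$ as distributions.

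For any $C_c^\infty$ vector-field $\xi$, completing the square gives
\[
\int\big(2\inr{H_\eps Sx-\nabla\phi_\eps}{\xi}-\inr{H_\eps\xi}{\xi}\big)\,d\gamma\le\Lambda_\eps .
\]
Take $\xi=\chi\cdot(Sx-w)$ with a cutoff function $0\le\chi\le1$, and let $\eps\to0$. By \eqref{eq:hess}, we obtain the claim with the factor $2\chi-\chi^2$ in the integrand. Now let $\chi\uparrow1$.
\end{proof}

\begin{proposition}\label{prop:concave}
For every $v\in\interior\Delta$, the function $G\mapsto h(v,G)$ is concave on $\{G\ge0\}$. Consequently, if $G>0$ and $L=L(v,G)$, then
\begin{equation}\label{eq:tangent}
2h(v,G')\le h(v,G)+\tr(LG')\qquad\text{for all }G'\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
By continuity, it suffices to check second derivatives at $G=BB^T>0$, where $B:\R^{q-1}\to E$ is invertible. Every line through $G$ has the form $G_t=B(\Id+tS)B^T$. Let $w$ be given by Lemma \ref{lem:poly}, and use the competitor $\lambda-\frac t2Bw$ in \eqref{eq:h}. This gives
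\[
h(v,G_t)\le J(t):=\int\psi\big((\Id+tS)^{1/2}x-\tfrac t2w\big)\,d\gamma-\inr{\lambda-\tfrac t2Bw}{v},
\]
with equality at $t=0$. At $t=0$, the argument of $\psi$ has first derivative $\frac12(Sx-w)$ and second derivative $-\frac14S^2x$. Hence
\[
4J''(0)=\sum_{i<j}|b_i-b_j|\int_{\Sigma^0_{ij}}\inr{Sx-w}{\nu_{ij}}^2\,d\gamma^{m-1}-\Lambda\le0 .
\]
The chain rule is justified by mollifying $\psi$, because the integral pairs $\psi$ with a Gaussian density depending smoothly on $t$. So the second derivative of $h(v,G_t)$ at $0$ is non-positive. By Lemma \ref{lem:smooth}, \eqref{eq:tangent} is the tangent inequality at $G$.
\end{proof}

\begin{corollary}[Moment Inequality]\label{cor:moment}
Let $f,Z,M$ be as in Lemma \ref{lem:dual}(i), let $G>0$ and $L=L(v,G)$. Then
\[
\D:=h(v,G)-\tr(M^TL^{-1}M)\ge0 .
\]
More precisely, with $B=L^{-1}M$,
\begin{equation}\label{eq:split}
\D=\big[h(v,G)+\tr(LBB^T)-2h(v,BB^T)\big]+2\big[h(v,BB^T)-\inr{B}{M}\big],
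\end{equation}
and both brackets are non-negative.
\end{corollary}

\begin{proof}
The range of $M$ lies in $E$, since $\sum_if_i=1$. We have $\tr(LBB^T)=\inr BM=\tr(M^TL^{-1}M)$, which gives \eqref{eq:split}. Now use \eqref{eq:tangent} and Lemma \ref{lem:dual}(i).
\end{proof}

\section{Proof of the Isoperimetric Inequalities}\label{sec:flow}

Let $(\M,g,\mu)$ be as in Theorem \ref{thm:maps}. Let $T_t$ be the semigroup generated by $\Delta_g-\inr{\nabla W}{\nabla}$, and let $X_t=X_t^x$ be the associated diffusion started at $x$. It is non-explosive, and is driven by $\sqrt2$ times a standard Brownian motion $\beta$ in $T_x\M$.

\subsection{Monotonicity along the heat flow}

\begin{lemma}\label{lem:bismut}
For every $x\in\M$ and $t>0$, one can couple $X_t$ with a standard Gaussian vector $Z$ in $T_x\M$ so that, for all bounded Borel $f:\M\to\R^q$,
\[
\sqrt{e^{2t}-1}\;\nabla T_tf(x)=\E\,f(X_t)Z^T .
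\]
\end{lemma}

\begin{proof}
In Gauss space, take $X_t=e^{-t}x+\sqrt{1-e^{-2t}}Z$ and differentiate Mehler's formula.

In general we use Bismut's formula \cite{EL}, \cite[Section 2.2]{FYWang}. Under our curvature bound, it provides an adapted matrix process $Q_s$ of operator norm at most $e^{-s}$ such that
\[
\nabla T_tf(x)=\frac1{\sqrt2}\,\E\Big[f(X_t)\Big(\int_0^t\ell'(s)Q_s\,d\beta_s\Big)^T\Big]
\]
for all $\ell\in C^1[0,t]$ with $\ell(0)=0$ and $\ell(t)=1$. Choose $\ell'(s)=2e^{2s}/(e^{2t}-1)$. Put $R_s=e^sQ_s$, and let $\beta'$ be an independent Brownian motion. By L\'evy's characterization, $d\tilde\beta=R\,d\beta+(\Id-RR^T)^{1/2}d\beta'$ defines a Brownian motion. So
\[
Z:=\sqrt{\frac{2}{e^{2t}-1}}\int_0^te^s\,d\tilde\beta_s
\]
is standard Gaussian. Its $\beta'$-part has mean zero given $\beta$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:mono}
Let $G>0$, and let $f:\M\to\Delta$ be Borel with mean $v\in\interior\Delta$. Put $f_t=T_tf$, which takes values in $\interior\Delta$, and $M_t=\sqrt{e^{2t}-1}\,\nabla f_t$. Set
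\[
\D_t:=h(f_t,G)-\tr\big(M_t^TL(f_t,G)^{-1}M_t\big),\qquad\F(t):=\frac{1}{\sqrt{1-e^{-2t}}}\int h(f_t,G)\,d\mu,
\]
and $\F(\infty):=h(v,G)$. Then $\D_t\ge0$, and for $0<s<s'\le\infty$,
\begin{equation}\label{eq:mono}
\F(s)-\F(s')\ge\int_s^{s'}\frac{e^{-2t}}{(1-e^{-2t})^{3/2}}\int\D_t\,d\mu\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:bismut} and Corollary \ref{cor:moment} give $\D_t\ge0$. Suppose first that $f$ takes values in a compact convex subset of $\interior\Delta$. Then so does $f_t$, and the derivatives of $h$ are bounded there. Integration by parts and Lemma \ref{lem:smooth} give
\[
\frac d{dt}\int h(f_t,G)\,d\mu=\frac1{e^{2t}-1}\int\tr\big(M_t^TL(f_t,G)^{-1}M_t\big)\,d\mu .
\]
Hence $\F'(t)=-e^{-2t}(1-e^{-2t})^{-3/2}\int\D_t\,d\mu$. Also $f_t\to v$ in $L^2(\mu)$ as $t\to\infty$, so \eqref{eq:mono} holds with equality. In general, apply this to $(1-\eps)f+\eps v$ and let $\eps\to0$, using the boundedness of $h$ and Fatou's lemma.
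\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:maps} and \ref{thm:tensions}(i)]
The functional $\MC$ is invariant under translations and $1$-homogeneous under dilations. By gluing couplings,
\begin{equation}\label{eq:MClip}
|\MC(\law Y)-\MC(\law Y')|\le\sqrt k\,(\E|Y-Y'|^2)^{1/2}.
\end{equation}
If $Z'$ is standard Gaussian, then $\MC(\law AZ')\le\norm A_*$, since $\E Z'Z^T$ has operator norm at most $1$ under any coupling. For $u\in L^2(\mu;\R^k)$, put
\[
\F_u(t):=\frac1{\sqrt{1-e^{-2t}}}\int\MC\big(\law u(X_t^x)\big)\,d\mu(x),\qquad\F_u(\infty):=\MC(u_\#\mu).
\]
By \eqref{eq:MClip} and the invariance of $\mu$, $\F_u(t)$ is continuous in $u\in L^2(\mu)$ for each $t\in(0,\infty]$.

Suppose $u$ takes finitely many values $b_i$, on sets of positive measure. We may assume $\sum_ib_i=0$. By Lemma \ref{lem:dual}(iii), $\F_u$ is the function $\F$ associated with the indicators of these sets and with $G=BB^T$. Apply Proposition \ref{prop:mono} to $G+\eps\,\Id$ and let $\eps\to0$. This shows that $\F_u$ is non-increasing on $(0,\infty]$. By density, the same holds for all $u\in L^2(\mu;\R^k)$.

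For $u\in C_c^\infty$, It\^o's formula gives $u(X_t)=u(x)+\sqrt2\,\nabla u(x)\beta_t+r_t$. As $t\to0$, the $L^2$ norm of $r_t$ is $o(\sqrt t)$ for each $x$, and $O(\sqrt t)$ uniformly in $x$. Dominated convergence yields $\F_u(0+)\le\TV_*(u)$. Therefore
\begin{equation}\label{eq:sandwich}
\MC(u_\#\mu)\le\F_u(t)\le\TV_*(u)\qquad\text{for all }t>0 .
\end{equation}

This extends to all $u\in L^2(\mu)$ with $\TV_*(u)<\infty$, because there are $u_l\in C_c^\infty$ with $u_l\to u$ in $L^2(\mu)$ and $\limsup\TV_*(u_l)\le\TV_*(u)$. We recall the standard construction. Multiplying by $1$-Lipschitz cutoffs equal to $1$ on large balls, we may assume that $u$ has compact support. Take a finite partition of unity $\chi_\alpha$ near this support, subordinate to charts, and set $u_\eps=\sum_\alpha(\chi_\alpha u)*\zeta_\eps$. In $Du_\eps$, the terms containing $\nabla\chi_\alpha$ sum to a function tending to $0$ in $L^1$. The other terms contribute at most $\TV_*(u)+o(1)$, by convexity of the norm and continuity of $g$ and $W$. This proves \eqref{eq:maps}.

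Finally, let $u=\sum_ic_i1_{\Omega_i}$. Then $Du=\sum_{i<j}(c_j-c_i)\n_{ij}^T\,\calH^{n-1}|_{\Sigma_{ij}}$, and $\norm{(c_j-c_i)\n_{ij}^T}_*=d_{ij}$. Since $\MC(u_\#\mu)=I_c(v)$, the assertions about clusters follow.
\end{proof}

\subsection{Two remainder estimates}

From now on we work in Gauss space. Suppose that $G=CC^T>0$. For a Borel partition $\Theta$ of $\R^n$ with $\gamma(\Theta)\in\interior\Delta$, let $M(\Theta)$ be the matrix with rows $\int_{\Theta_i}x\,d\gamma$. Let $\D(\Theta)$ be the corresponding deficit in Corollary \ref{cor:moment}. For $0<\rho<1$ and $x\in\R^n$, put
\[
\sigma:=\sqrt{1-\rho^2},\qquad\Omega^{\rho,x}:=\frac{\Omega-\rho x}{\sigma},\qquad U_\rho f(x):=\int f(\rho x+\sigma x')\,d\gamma(x').
\]
With $1_\Omega=(1_{\Omega_i})_i$, we have
\begin{equation}\label{eq:copies}
\gamma(\Omega^{\rho,x})=U_\rho1_\Omega(x),\qquad M(\Omega^{\rho,x})=\frac\sigma\rho\,\nabla U_\rho1_\Omega(x).
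\end{equation}

\begin{corollary}\label{cor:remainder}
Let $G=CC^T>0$ and $v\in\interior\Delta$. Every cluster $\Omega$ of measure $v$ satisfies
\begin{equation}\label{eq:deficit}
P_c(\Omega)-I_c(v)\ge\int_0^1\rho\int\D(\Omega^{\rho,x})\,d\gamma(x)\,d\rho .
\end{equation}
Moreover, with $A_{ij}$ and $L$ as in Lemma \ref{lem:smooth}, every $B:\R^m\to E$ satisfies
\begin{equation}\label{eq:strict}
h(v,G)+\tr(LBB^T)-2h(v,BB^T)\ge\sum_{i<j}\frac{A_{ij}}{d_{ij}}\big(|b_i-b_j|-d_{ij}\big)^2 .
\end{equation}
\end{corollary}

\begin{proof}
For $f=1_\Omega$ and $\rho=e^{-t}$, \eqref{eq:copies} gives $\D_t(x)=\D(\Omega^{\rho,x})$. So \eqref{eq:deficit} follows from \eqref{eq:mono} and \eqref{eq:sandwich}. Next, apply \eqref{eq:maps} to $\sum_ib_i1_{\Omega^0_i}$, where $\Omega^0$ is a power cluster of measure $v$ for the sites $c$. It gives $h(v,BB^T)\le\sum_{i<j}A_{ij}|b_i-b_j|$. Since $h(v,G)=\sum A_{ij}d_{ij}$ and $\tr(LBB^T)=\sum A_{ij}|b_i-b_j|^2/d_{ij}$, we obtain \eqref{eq:strict}.
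\end{proof}

\section{Proof of the Stability Theorem}\label{sec:stability}

We prove Theorem \ref{thm:tensions}(iii), which contains Theorem \ref{thm:stability}. Thus $n\ge k=q-1$, and $C:\R^k\to E$ is invertible. Fix $v$ and a compact convex neighborhood $V\subset\interior\Delta$ of $v$. Write $L(\cdot)=L(\cdot,CC^T)$. In this section, the constants implicit in $\lesssim$ and $\mathcal O(\cdot)$ depend only on $c$ and $v$, and never on $n$.

For a partition $\Theta$ with $\gamma(\Theta)\in\interior\Delta$, define
\[
K(\Theta):=C^TM(\Theta),\qquad N(\Theta):=I_c(\gamma(\Theta))-\norm{K(\Theta)}_* .
\]
Recall that $\norm K_*=\max\{\inr OK:OO^T=\Id\}$ for a $k\times n$ matrix $K$. By Lemma \ref{lem:dual}(i), $N\ge0$. For $q=2$, $N$ is the barycentric asymmetry of \cite{Eldan,BBJ}. Our aim is to bound $N(\Omega)$ by the perimeter deficit.

\subsection{Stability of the moment inequality}

\begin{lemma}\label{lem:momentstab}
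If $v'=\gamma(\Theta)\in V$, then $N(\Theta)\lesssim\D(\Theta)$. Moreover, there is $O'$ with $O'O'^T=\Id$ and $\norm{M(\Theta)-L(v')CO'}^2\lesssim\D(\Theta)$.
\end{lemma}

\begin{proof}
Write $M=M(\Theta)$, $\D=\D(\Theta)$, $L=L(v')$ and $B=L^{-1}M$. Bessel's inequality gives $\norm M\le1$, so $\norm B\lesssim1$. By \eqref{eq:split} and \eqref{eq:strict}, $\big||b_i-b_j|-d_{ij}\big|\lesssim\sqrt\D$ for all $i\ne j$. Hence $\norm{BB^T-CC^T}\lesssim\sqrt\D$. Write $B=CY$, and take a polar decomposition $Y=(YY^T)^{1/2}O'$. Then
\[
\norm{Y-O'}=\norm{(YY^T)^{1/2}-\Id}\le\norm{YY^T-\Id}\lesssim\sqrt\D ,
\]
which is the second claim. Expanding the square and using $\tr(LCC^T)=I_c(v')$, we get
\[
2N(\Theta)\le2\big(I_c(v')-\inr{CO'}{M}\big)=\D+\norm{L^{1/2}(B-CO')}^2\lesssim\D .\qedhere
\]
\end{proof}

\subsection{The comparison cluster}

Fix a cluster $\Omega$ of measure $v$, and put $\delta=P_c(\Omega)-I_c(v)$ and $N=N(\Omega)$. Take a polar decomposition $K(\Omega)=S_0O$, with $S_0\ge0$ and $OO^T=\Id$. Choose orthogonal coordinates $x=(z,y)\in\R^k\times\R^{n-k}$ with $z=Ox$. Let $\Omega^0=\Omega(O,\lambda)$, $\lambda\in E$, be the power cluster of measure $v$. Its normals are $\n^0_{ij}=O^T(c_j-c_i)/d_{ij}$.

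Write $\lambda=-Cz_0$, and set
\[
\ell_i(z):=\inr{c_i}{z-z_0},\qquad\psi:=\max_i\ell_i,\qquad\tau(x):=\psi(z)-\ell_i(z)\quad\text{for }x\in\Omega_i .
\]
Since $\inr{O}{K(\Omega)}=\norm{K(\Omega)}_*$, Lemma \ref{lem:dual}(i) gives
\begin{equation}\label{eq:Ntau}
N=\int\tau\,d\gamma .
\end{equation}
By the divergence theorem, $\sum_{i<j}d_{ij}\int_{\Sigma_{ij}}\inr{\n_{ij}}{\n^0_{ij}}\,d\gamma^{n-1}=\sum_i\int_{\Omega_i}\inr{c_i}{z}\,d\gamma=\norm{K(\Omega)}_*$. Therefore
\begin{equation}\label{eq:excess}
\frac12\sum_{i<j}d_{ij}\int_{\Sigma_{ij}}|\n_{ij}-\n^0_{ij}|^2\,d\gamma^{n-1}=\delta+N .
\end{equation}

\subsection{A Hardy-type inequality}

\begin{lemma}\label{lem:hardy}
There is $R=R(c,v)$ such that $N\lesssim\delta+\int_{\{|z|\le R\}}\tau\,d\gamma$.
\end{lemma}

\begin{proof}
Let $p=(z-z_0,0)\in\R^n$ and $\omega=(1+|p|^2)^{-1}$. The vector-fields $\xi_i=-(\psi-\ell_i)\,\omega p$ are bounded and Lipschitz. The function $\psi-\ell_i$ is $1$-homogeneous in $p$, so Euler's identity gives, almost everywhere,
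\[
\dv\xi_i-\inr{x}{\xi_i}=(\psi-\ell_i)\,\vartheta,\qquad\vartheta(z):=\omega\inr{z}{z-z_0}-(k+1)\omega+2\omega^2|p|^2 .
\]
The function $\vartheta$ does not depend on $n$, is bounded, and tends to $1$ as $|z|\to\infty$.

We have $\xi_i-\xi_j=-d_{ij}\inr{\n^0_{ij}}{p}\,\omega p$. Apply the divergence theorem to $\xi_i$ on $\Omega_i$, which is justified by mollifying and cutting off, and sum over $i$:
\[
\int\tau\vartheta\,d\gamma=-\sum_{i<j}d_{ij}\int_{\Sigma_{ij}}\omega\inr{\n^0_{ij}}{p}\inr{\n_{ij}}{p}\,d\gamma^{n-1}.
\]
Using $-ab\le(a-b)^2/4$, $\omega|p|^2\le1$ and \eqref{eq:excess}, the right side is at most $(\delta+N)/2$. Choose $R$ so that $\vartheta\ge3/4$ for $|z|>R$. By \eqref{eq:Ntau},
\[
\tfrac34N-\big(\tfrac34+\sup|\vartheta|\big)\int_{\{|z|\le R\}}\tau\,d\gamma\le\tfrac12\delta+\tfrac12N .\qedhere
\]
\end{proof}

\subsection{A smoothing estimate}

We compare the measures and moments of the copies of $\Omega$ and $\Omega^0$ through
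\begin{align*}
a_\rho(x)&:=\gamma(\Omega^{\rho,x})-\gamma((\Omega^0)^{\rho,x}),\\
Y_\rho(x)&:=\big[M(\Omega^{\rho,x})-M((\Omega^0)^{\rho,x})\big]-\big[M(\Omega)-M(\Omega^0)\big].
\end{align*}

\begin{lemma}\label{lem:smoothing}
We have $\big(\sum_i\gamma(\Omega_i\triangle\Omega^0_i)\big)^2\lesssim N$. For $0<\rho\le1/4$,
\[
\int\big(|a_\rho|^2+\norm{Y_\rho}^2\big)\,d\gamma\lesssim\rho^2N .
\]
\end{lemma}

\begin{proof}
Let $f=1_\Omega-1_{\Omega^0}$, $w(z)=e^{|z|^2/10}$ and $m(z)=\min_{i\ne j}|\ell_i(z)-\ell_j(z)|$. Then $\tau\ge m$ almost everywhere on $\{f\ne0\}$. So for almost every $y$ and every $s>0$,
\[
\int_{\{z:f(z,y)\ne0\}}w\,d\gamma(z)\le\frac1s\int\tau(z,y)\,d\gamma(z)+\int_{\{m\le sw\}}w\,d\gamma(z).
\]
In the shell $j\le|z|<j+1$, the set $\{m\le sw\}$ is covered by $\binom q2$ slabs of width $\lesssim se^{(j+1)^2/10}$. The last integral is therefore
\[
\lesssim s\sum_{j\ge0}(j+1)^{k-1}e^{(j+1)^2/5-j^2/2}\lesssim s .
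\]
Optimizing in $s$, squaring and integrating in $y$, we find
\begin{equation}\label{eq:slices}
\int\Big(\int|f(z,y)|\,w(z)\,d\gamma(z)\Big)^2d\gamma(y)\lesssim N .
\end{equation}
The first claim follows from $w\ge1$ and Jensen's inequality.

Let $p_\rho$ be the Mehler kernel on $\R^k$, relative to $\gamma$. Then
\[
\norm{p_{1/2}(z,\cdot)}_{L^2(\gamma)}^2=p_{1/4}(z,z)=(16/15)^{k/2}w(z)^2 .
\]
The operator $U_{1/2}$ is the product of the corresponding operators in $z$ and in $y$, and the latter is an $L^2$ contraction. Minkowski's inequality and \eqref{eq:slices} thus give $\norm{U_{1/2}f}_2^2\lesssim N$.

Let $f=\sum_{j\ge1}f_j$ be the Hermite expansion by degree. There is no constant term, because $\gamma(\Omega)=\gamma(\Omega^0)$. We have shown that $\sum_j4^{-j}\norm{f_j}_2^2\lesssim N$. By \eqref{eq:copies}, $a_\rho=U_\rho f$ and $Y_\rho=\frac\sigma\rho\nabla U_\rho f-\nabla f_1$. Hence
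\[
\int|a_\rho|^2d\gamma=\sum_{j\ge1}\rho^{2j}\norm{f_j}_2^2,\qquad\int\norm{Y_\rho}^2d\gamma=(1-\sigma)^2\norm{f_1}_2^2+\sigma^2\sum_{j\ge2}j\rho^{2j-2}\norm{f_j}_2^2 .
\]
For $\rho\le1/4$, the coefficient of $\norm{f_j}_2^2$ in each expression is at most $32\rho^24^{-j}$.
\end{proof}

\subsection{One comparison cluster for all copies}

\begin{lemma}\label{lem:pointwise}
There is $r=r(c,v)\in(0,1/4]$ such that, whenever $0<\rho\le r$ and $\rho|Ox|\le r$,
\begin{equation}\label{eq:pointwise}
U_\rho\tau(x)\lesssim\D(\Omega^{\rho,x})+|a_\rho(x)|^2+\norm{Y_\rho(x)}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\tau\lesssim1+|z|$, the left side is $\lesssim1$. As $r$ will depend only on $c$ and $v$, we may assume that the right side is at most $r^2$. The constants in $\mathcal O(r)$ below do not depend on $r$.

Put $\Theta=\Omega^{\rho,x}$, $v'=\gamma(\Theta)$ and $K=K(\Theta)$. The cluster $(\Omega^0)^{\rho,x}$ is the power cluster $\Omega(O,\lambda')$, where
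\[
\lambda'=(\lambda+\rho\,COx)/\sigma=\lambda+\mathcal O(r).
\]
Let $v^0$ be its measure. Both $v^0$ and $v'=v^0+a_\rho(x)$ are within $\mathcal O(r)$ of $v$, so they lie in $V$ if $r$ is small. By the definition of $\tau$, and since $\nabla I_c(v^0)=-\lambda'$,
\begin{align*}
\sigma^{-1}U_\rho\tau(x)&=\Psi(\lambda',CC^T)-\inr{\lambda'}{v'}-\inr OK\\
&=\big[I_c(v^0)+\inr{\nabla I_c(v^0)}{v'-v^0}-I_c(v')\big]+N(\Theta)+\big[\norm K_*-\inr OK\big].
\end{align*}
The first bracket is $\lesssim|a_\rho(x)|^2$ by Taylor's theorem, and $N(\Theta)\lesssim\D(\Theta)$ by Lemma \ref{lem:momentstab}. It remains to bound the last bracket.

By Lemma \ref{lem:smooth} and the definition of $Y_\rho$,
\[
K=SO+Y,\qquad S:=S_0+C^T\big(L(v^0)-L(v)\big)C,\qquad Y:=C^TY_\rho(x).
\]
The matrix $S$ is symmetric, and its eigenvalues are at least $-\mathcal O(r)$ because $S_0\ge0$. Let $s_0>0$ be the minimum over $V$ of the least eigenvalue of $C^TL(\cdot)C$. By Lemma \ref{lem:momentstab}, all $k$ singular values of $K$ are at least $s_0-\mathcal O(r)$. Since $\norm Y=\mathcal O(r)$, the same holds for the singular values of $SO$, which are the absolute values of the eigenvalues of $S$. For small $r$, these two facts force $S\ge\frac{s_0}2\Id$.

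For any $O'$ with $O'O'^T=\Id$, we now have
\[
\inr{O'}K=\inr{S^{1/2}O'}{S^{-1/2}K}\le\tfrac12\tr S+\tfrac12\tr(K^TS^{-1}K)=\inr OK+\tfrac12\tr(Y^TS^{-1}Y).
\]
Thus $\norm K_*-\inr OK\lesssim\norm{Y_\rho(x)}^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:stability} and \ref{thm:tensions}(iii)]
Let $R$ and $r$ be given by Lemmas \ref{lem:hardy} and \ref{lem:pointwise}. Suppose that $\rho^2\le r^2/(2R^2+2k)$, and let $\Gamma=\{x:\rho|Ox|\le r\}$. By Chebyshev's inequality in $\R^k$, $U_\rho1_\Gamma\ge1/2$ on $\{|z|\le R\}$. Since $U_\rho$ is self-adjoint and $\tau\ge0$,
\[
\int_{\{|z|\le R\}}\tau\,d\gamma\le2\int_\Gamma U_\rho\tau\,d\gamma .
\]
Lemmas \ref{lem:hardy}, \ref{lem:pointwise} and \ref{lem:smoothing} now give
\[
N\lesssim\delta+\int\D(\Omega^{\rho,x})\,d\gamma(x)+\rho^2N .
\]
There is $\rho_1=\rho_1(c,v)>0$ such that, for all $\rho\le\rho_1$, this holds and its last term can be absorbed on the left. Multiply by $\rho$, integrate over $(0,\rho_1)$ and use \eqref{eq:deficit}. The result is
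\[
N\lesssim\delta .
\]
The two terms on the right of \eqref{eq:main} are bounded by Lemma \ref{lem:smoothing} and by \eqref{eq:excess}, respectively.
\end{proof}

\section{Uniqueness of Minimizers}\label{sec:unique}

We now allow affinely dependent sites. Some interfaces of a power cluster may then be empty, and more than three cells may meet in codimension two.

\begin{lemma}[Strict Concavity]\label{lem:strict}
Let $v\in\interior\Delta$, let $G$ be the Gram matrix of distinct points, and let $G'\ge0$. If $h(v,\cdot)$ is affine on the segment $[G,G']$, then $G'=G$.
\end{lemma}

\begin{proof}
Write $(G+G')/2=BB^T$, with $B:\R^m\to E$ injective. The rows $b_i$ are distinct and affinely span $\R^m$. The ranges of $G$ and $G'$ lie in that of $B$. So the segment is $G_t=B(\Id+tS)B^T$, $|t|\le1$, for a symmetric $S$ with $-\Id\le S\le\Id$. We must show that $S=0$. Let $\lambda,\psi,A_{ij},\nu_{ij}$ be as in Lemma \ref{lem:dual}(ii), and put $\Box=\tr(S\nabla^2)$.

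\emph{Step 1: interfaces.} Apply \eqref{eq:maps} to the map $(\Id+tS)^{1/2}\nabla\psi$. It gives
\[
h(v,G_t)\le\sum_{i<j}A_{ij}|b_i-b_j|\sqrt{1+t\inr{S\nu_{ij}}{\nu_{ij}}},
\]
with equality at $t=0$. An affine function can touch a concave function from below at an interior point only if the two coincide. Hence $\inr{S\nu_{ij}}{\nu_{ij}}=0$ whenever $A_{ij}>0$, and $h(v,G_t)$ is constant. This settles the case $m=1$. In general, \eqref{eq:hess} gives $\Box\psi=0$.

For $|t|<1$, let $\gamma_t$ be the centered Gaussian measure of covariance $\Id+tS$. Its density satisfies $\partial_t\gamma_t=\frac12\Box\gamma_t$. Therefore $\Psi(\lambda,G_t)=\int\psi\,d\gamma_t$ is constant, and $\lambda$ is a minimizer in \eqref{eq:h} for every such $t$. By Lemma \ref{lem:dual}(ii), the $\gamma_t$-measures of the cells of $\psi$ do not depend on $t$.

\emph{Step 2: faces of codimension two.} Put $\psi_\eps=\psi*\zeta_\eps$, $H_\eps=\nabla^2\psi_\eps\ge0$ and $\phi_\eps=\inr{S\nabla\psi_\eps}{\nabla\psi_\eps}$. Since $\Box\psi_\eps=0$, we have $\Box\phi_\eps=2\norm{H_\eps^{1/2}SH_\eps^{1/2}}^2$. The functions $\phi_\eps$ converge boundedly to a constant on each open cell. By Step 1,
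\begin{equation}\label{eq:codim2}
\int_0^{1/2}\!\!\int\norm{H_\eps^{1/2}SH_\eps^{1/2}}^2\,d\gamma_t\,dt=\int\phi_\eps\,d\gamma_{1/2}-\int\phi_\eps\,d\gamma_0\longrightarrow0 .
\end{equation}

For $p\in\R^m$, let $Q_p$ be the convex hull of those $b_i$ for which $(Bp+\lambda)_i=\psi(p)$. Let $F_p$ be the linear span of $Q_p-Q_p$. Suppose that $\dim F_p=2$, and let $\Pi$ be the orthogonal projection onto $F_p$. For small $x$, $\psi(p+x)$ is an affine function plus a $1$-homogeneous function of $\Pi x$. So for small $x$ and $\eps$,
\[
H_\eps(p+x)=\eps^{-1}H_*(\Pi x/\eps),
\]
where $H_*$ is continuous and independent of $\eps$. The matrix $H_*(0)$ is a positive combination of the projections onto the edge directions of the polygon $Q_p$, so its range is $F_p$.

For a small fixed $r$, the Lebesgue integral of $\norm{H_\eps^{1/2}SH_\eps^{1/2}}^2$ over $\{p+x:|\Pi x|\le\eps,\ |x-\Pi x|\le r\}$ is independent of small $\eps$. By \eqref{eq:codim2} it vanishes. Hence $H_*(0)^{1/2}SH_*(0)^{1/2}=0$, so the quadratic form $S$ vanishes on $F_p$.

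\emph{Step 3: induction.} Every face of $Q_p$ equals $Q_{p'}$ for some $p'$ near $p$. A polytope of dimension at least $3$ has three pairwise non-parallel facets, and a quadratic form vanishing on three distinct hyperplanes is zero. By induction, $S$ vanishes on every $F_p$ of dimension at least $2$. The closed cells contain no lines, since the $b_i$ affinely span $\R^m$. So they have vertices, and $F_p=\R^m$ at a vertex $p$. Thus $S=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensions}(ii)]
Power clusters give equality by Lemma \ref{lem:dual}. Conversely, suppose that $P_c(\Omega)=I_c(v)$. Let $G=CC^T$ and $G_\eps=G+\eps\,\Id$, and let $\D_\eps$ be the moment deficit associated with $G_\eps$. By continuity, the perimeter deficit of $\Omega$ for the tensions of $G_\eps$ tends to zero. By \eqref{eq:deficit}, there are a sequence $\eps\to0$ and a pair $(\rho,x)$ such that $\D_\eps(\Theta)\to0$, where $\Theta=\Omega^{\rho,x}$. Translates and dilates of power clusters are power clusters, so it suffices to identify $\Theta$. Put $v'=\gamma(\Theta)$ and $M=M(\Theta)$.

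Consider the interface measures $A^\eps_{ij}$ that define $L(v',G_\eps)$. They are at most $(2\pi)^{-1/2}$, so we may assume that they converge. For each proper non-empty set $J$ of indices, the single-bubble inequality bounds $\sum_{i\in J,j\notin J}A^\eps_{ij}$ away from zero. The limiting weights therefore form a connected graph. As the sites are distinct, $L(v',G_\eps)$ converges to some $L>0$.

Let $B=L^{-1}M$. Pass to the limit in \eqref{eq:tangent}, in the trace identity of Lemma \ref{lem:smooth}, and in \eqref{eq:split}. We find that the affine function
\[
G'\mapsto\tfrac12\big(h(v',G)+\tr(LG')\big)
\]
dominates $h(v',\cdot)$ and agrees with it at $G$ and at $BB^T$. We also find that $\inr BM=h(v',BB^T)$.

By concavity, $h(v',\cdot)$ is affine on $[G,BB^T]$, so Lemma \ref{lem:strict} gives $BB^T=CC^T$. Since $C$ is injective, $B=CO$ with $OO^T=\Id$. In particular $n\ge k$. Finally, equality in Lemma \ref{lem:dual}(i) says that the $i$-th coordinate of $COx+\lambda$ is maximal for almost every $x\in\Theta_i$, where $\lambda$ is a minimizer for $(v',G)$. Ties have measure zero, so $\Theta=\Omega(O,\lambda)$ up to null-sets.
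\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

\subsection{Sharpness of the exponent}

Let $n\ge2$, and start from a simplicial cluster of measure $v$. Take a small ball centered on $\Sigma_{12}$ that meets only the first two cells. Let $\phi\ne0$ be a smooth function on $\Sigma_{12}$, compactly supported in the ball, with Gaussian mean zero. By the implicit function theorem, we may replace the interface inside the ball by the graph of $t\phi+\mathcal O(t^2)$ while keeping the measure $v$. The deficit is smooth in $t$, non-negative, and zero at $t=0$. Hence it is $\mathcal O(t^2)$.

In any simplicial cluster, the first two cells are separated by a hyperplane. Since $\phi$ is at positive $L^1$ distance from the affine functions, the perturbed first cell differs inside the ball from every halfspace by a set of measure at least a constant times $|t|$. So the distance to every simplicial cluster is at least of order $|t|$, and no exponent smaller than $2$ is possible in \eqref{eq:main}.

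\subsection{Remaining questions}

Theorem \ref{thm:tensions} identifies the minimizers for arbitrarily many cells in a fixed dimension, provided the tensions are distances between points of $\R^n$. Equal tensions are not of this form when $q>n+1$. In that case the theorem only shows that the simplicial lower bound is strict, and the minimizers remain unknown. We have also not determined how the best constant $\kappa$ depends on $q$ and $v$, nor the rate of stability for affinely dependent sites.

\appendix

\section{An $L^2$ Estimate for Hessian Metrics}\label{app:L2}

We prove Proposition \ref{prop:L2}. The argument is a real-variable form of H\"ormander's method \cite{Hormander}, \cite[Chapter VIII]{Demailly}.

Equip $\R^m$ with the Riemannian metric $H$ and the measure $\gamma$. Let $d$ be the maximal exterior derivative on $L^2$ forms, and $d^*$ its Hilbert space adjoint. We sum over repeated indices and write $\partial_a^*=x_a-\partial_a$, so that $\partial_a\partial_r^*=\partial_r^*\partial_a+\delta_{ar}$. For a $2$-form $\eta$, let $\omega=H^{-1}\eta H^{-1}$ be the antisymmetric matrix obtained by raising its indices.

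\begin{lemma}\label{lem:bochner}
Every $2$-form $\eta$ in the domains of $d$ and $d^*$ satisfies
\[
\int\tr(\omega H\omega^T)\,d\gamma\le\norm{d^*\eta}_2^2+\norm{d\eta}_2^2 .
\]
\end{lemma}

\begin{proof}
The metric is uniformly equivalent to the Euclidean one. Multiplying by cutoffs $\chi(x/R)$ and then mollifying (Friedrichs' lemma), we can approximate $\eta$ in the graph norm of $d$ and $d^*$. So we may assume $\eta\in C_c^\infty$.

For a $1$-form $\alpha$, the pointwise inner product of $d\alpha$ and $\eta$ is $\omega^{ab}\partial_a\alpha_b$. Hence $d^*\eta$, with its index raised, is $\partial_a^*\omega^{ab}$. The tensor $\partial_aH_{bs}=\psi_{abs}$ is symmetric, so its contraction with an antisymmetric pair of indices vanishes. Using this twice,
\begin{align*}
\norm{d^*\eta}_2^2&=\int H_{bs}\,\partial_a^*\omega^{ab}\,\partial_r^*\omega^{rs}\,d\gamma=\int\partial_a^*(H_{bs}\omega^{ab})\,\partial_r^*\omega^{rs}\,d\gamma\\
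&=\int H_{bs}\omega^{ab}\big(\omega^{as}+\partial_r^*\partial_a\omega^{rs}\big)\,d\gamma\\
&=\int\tr(\omega H\omega^T)\,d\gamma+\int H_{bs}\,\partial_r\omega^{ab}\,\partial_a\omega^{rs}\,d\gamma .
\end{align*}
It remains to check that $|d\eta|^2+H_{bs}\,\partial_r\omega^{ab}\,\partial_a\omega^{rs}\ge0$ pointwise. Both terms are invariant under linear changes of coordinates, so we may assume that $H=\Id$ at the given point. Put $T_{rab}=\partial_r\omega^{ab}$. At that point,
\[
\partial_r\eta_{ab}=T_{rab}+\psi_{ras}\omega^{sb}-\psi_{brs}\omega^{sa}.
\]
The last two terms cancel in the cyclic sum over $(r,a,b)$. Since $T_{abr}=-T_{arb}$,
\[
|d\eta|^2=\frac16\sum_{r,a,b}(T_{rab}+T_{abr}+T_{bra})^2=\frac12\sum_{r,a,b}T_{rab}^2-\sum_{r,a,b}T_{rab}T_{arb}.
\]
The last sum is exactly $H_{bs}\,\partial_r\omega^{ab}\,\partial_a\omega^{rs}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
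Let $\alpha$ be the $1$-form with coefficients $HSx$, and let $\Lambda=\int\tr(SHS)\,d\gamma$. The third derivatives of $\psi$ cancel in $d\alpha$, which is therefore a bounded closed form. Its pointwise inner product with a $2$-form $\eta$ is $\tr(\omega HS)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
|\inr{d\alpha}{\eta}_{L^2}|^2\le\Lambda\int\tr(\omega H\omega^T)\,d\gamma .
\end{equation}

Given $\eta\in C_c^\infty$, write $\eta=\eta_1+\eta_2$ with $\eta_1\in\ker d$ and $\eta_2\perp\ker d$. Then $\eta_2$ is orthogonal to the range of $d$, so $d^*\eta_2=0$ and $d^*\eta_1=d^*\eta$. Applying \eqref{eq:CS} and Lemma \ref{lem:bochner} to $\eta_1$, we get
\[
|\inr{d\alpha}{\eta}_{L^2}|^2=|\inr{d\alpha}{\eta_1}_{L^2}|^2\le\Lambda\,\norm{d^*\eta}_2^2 .
\]
By the Hahn--Banach and Riesz theorems, there is a $1$-form $\alpha'$ with $\norm{\alpha'}_2^2\le\Lambda$ and $d\alpha'=d\alpha$ as distributions. The closed form $\alpha-\alpha'$ on $\R^m$ equals $d\phi$ for some $\phi\in W^{1,2}_{\mathrm{loc}}$. Finally, $\norm{\alpha'}_2^2=\int|HSx-\nabla\phi|^2_{H^{-1}}\,d\gamma$.
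\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} D. Bakry and M. Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123 (1996).

\bibitem{BBJ} M. Barchiesi, A. Brancolini and V. Julin. Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality. \emph{Ann. Probab.} 45 (2017).

\bibitem{Borell} C. Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30 (1975).

\bibitem{Brenier} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{CK} E. A. Carlen and C. Kerce. On the cases of equality in Bobkov's inequality and Gaussian rearrangement. \emph{Calc. Var. Partial Differential Equations} 13 (2001).

\bibitem{CFMP} A. Cianchi, N. Fusco, F. Maggi and A. Pratelli. On the isoperimetric deficit in Gauss space. \emph{Amer. J. Math.} 133 (2011).

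\bibitem{CLM} M. Cicalese, G. P. Leonardi and F. Maggi. Sharp stability inequalities for planar double bubbles. \emph{Interfaces Free Bound.} 19 (2017).

\bibitem{Demailly} J.-P. Demailly. \emph{Complex Analytic and Differential Geometry}. Online book, 2012.

\bibitem{Ehrhard} A. Ehrhard. In\'egalit\'es isop\'erim\'etriques et int\'egrales de Dirichlet gaussiennes. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984).

\bibitem{Eldan} R. Eldan. A two-sided estimate for the Gaussian noise stability deficit. \emph{Invent. Math.} 201 (2015).

\bibitem{EL} K. D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. \emph{J. Funct. Anal.} 125 (1994).

\bibitem{Heilman} S. Heilman. Stable Gaussian minimal bubbles. arXiv:1901.03934.

\bibitem{Hormander} L. H\"ormander. $L^2$ estimates and existence theorems for the $\bar\partial$ operator. \emph{Acta Math.} 113 (1965).

\bibitem{Lawlor} G. R. Lawlor. Double bubbles for immiscible fluids in $\R^n$. \emph{J. Geom. Anal.} 24 (2014).

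\bibitem{LWXZ} C. Lu, G. Wang, C. Xia and X. Zhang. Spherical and Euclidean multi-bubble problem: critical case. arXiv:2612.11573.

\bibitem{Maggi} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

\bibitem{MN} E. Milman and J. Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.} 195 (2022).

\bibitem{MN2} E. Milman and J. Neeman. The structure of isoperimetric bubbles on $\R^n$ and $\mathbb S^n$. \emph{Acta Math.} 234 (2025).

\bibitem{MX} E. Milman and B. Xu. Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable. arXiv:2504.11185.

\bibitem{MoN} E. Mossel and J. Neeman. Robust dimension free isoperimetry in Gaussian space. \emph{Ann. Probab.} 43 (2015).

\bibitem{Qin} Z. Qin. Sectional curvature and the rigidity of Perelman's width. arXiv:2611.36711.

\bibitem{ST} V. N. Sudakov and B. S. Tsirelson. Extremal properties of half-spaces for spherically invariant measures. \emph{Zap. Nauchn. Sem. LOMI} 41 (1974).

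\bibitem{FYWang} F.-Y. Wang. \emph{Analysis for Diffusion Processes on Riemannian Manifolds}. World Scientific, 2014.

\bibitem{Wang} Z. Wang. Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue. arXiv:2612.10723.

\bibitem{Xu} Z.-F. Xu. The critical case of the spherical and Euclidean multi-bubble inequalities. arXiv:2612.13811.

\bibitem{Zhang} Y. Zhang. Sharp quantitative stability of Euclidean double bubbles in all dimensions. arXiv:2612.00655.

\end{thebibliography}

\end{document}
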